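# Finite-time blow-up at a no-slip wall for the compressible Navier–Stokes equations with arbitrarily small energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the whole space, and under slip boundary conditions, the barotropic compressible Navier–Stokes equations have global regular solutions whenever the initial energy is small, even with large oscillations and vacuum. We prove that this fails for the no-slip condition. In every smooth bounded or exterior domain in two or three dimensions, for every $\gamma>1$ and all physical viscosities, we construct a strong solution whose density blows up at a prescribed boundary point. The fluid starts from rest, there is no force, and the energy and the blow-up time are arbitrarily small. We deduce that small energy gives no bound on the density even for $C^\infty$ data without vacuum.

## 1. Introduction

Let $d\in\{2,3\}$, and let $\Omega\subset\mathbb R^d$ be a bounded or exterior domain with smooth, compact, nonempty boundary. We study
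$$\rho_t+\operatorname{div}(\rho u)=0,\qquad \rho(u_t+u\cdot\nabla u)+\nabla P=\mathcal Lu,\qquad u|_{\partial\Omega}=0,\tag{1.1}$$
where
$$\mathcal L=\mu\Delta+(\mu+\lambda)\nabla\operatorname{div},\qquad \mu>0,\quad 2\mu+d\lambda\ge0,\qquad P=\rho^\gamma,\quad\gamma>1 .$$
A constant in front of $\rho^\gamma$ can be scaled away. Fix a reference density $\rho_*>0$, which is the far-field density if $\Omega$ is exterior.

A *strong solution* on $[0,T']$ is a solution with $\rho\ge0$ such that, for some $q>d$,
$$\begin{gathered}\rho-\rho_*\in C([0,T'];H^1\cap W^{1,q}),\qquad u\in C([0,T'];H^1_0\cap H^2)\cap L^2(0,T';W^{2,q}),\\ u_t\in L^2(0,T';H_0^1),\qquad \sqrt\rho\,u_t\in L^\infty(0,T';L^2).\end{gathered}\tag{1.2}$$
This is the standard local well-posedness class of Cho, Choe and Kim [6]. Their compatibility condition is $-\mathcal Lu_0+\nabla P(\rho_0)\in\sqrt{\rho_0}\,L^2$.

### Known results

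*Small energy.* Building on Hoff [11], Huang, Li and Xin [12] proved that in $\mathbb R^3$ data with $0\le\rho_0\le\bar\rho$, $\|\nabla u_0\|_2\le M$ and small energy generate global classical solutions with $\rho\le2\bar\rho$. The energy threshold involves neither derivatives of $\rho_0$ nor a lower bound for it. Cai and Li [3] and Cai, Li and Lü [4] proved the same under slip conditions, in bounded and exterior domains respectively. Xu and Zhong [22] give a slip version for strong solutions with $\rho_0\in W^{1,q}$, $3<q<6$.

For the no-slip condition only partial results are known.

- Perepelitsa [17] treats perturbations of a positive state in the half-space, assuming a Hölder condition at the boundary and small $\mu/(\mu+\lambda)$.
- Fan and Li [9] allow all viscosities and interior vacuum in bounded domains. Their threshold depends on a positive lower bound and an $H^2$ bound for $\rho_0$ near the wall.
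- Without such hypotheses, global weak solutions have been obtained for large $\lambda$ in special planar domains, with the density controlled only in a finite $L^s$ norm. See Wang and Zhong [20] and the work of Huang, Xin and Yan cited there.

*Blow-up.* Merle, Raphaël, Rodnianski and Szeftel [16] constructed smooth imploding solutions in $\mathbb R^3$; see also [2, 5, 18]. These are perturbations of Euler implosions, and the method requires $d=3$ and $\gamma<1+2/\sqrt3$. Earlier breakdown results rely on a vacuum region [21, 14] or on an external force [19].

### Results

**Theorem 1.** *Let $x_*\in\partial\Omega$ and $\varepsilon\in(0,1)$. There are $T,\beta\in(0,\varepsilon)$, $q\in(d,4)$ and a density $\rho_0$ with*
$$\begin{gathered}\rho_0-\rho_*\in H^1\cap W^{1,q},\qquad \rho_0^{-1/2}\nabla P(\rho_0)\in L^2,\\ \|\rho_0-\rho_*\|_2\le\varepsilon,\qquad 0<\rho_0\le\rho_*+\varepsilon\quad\text{on }\overline\Omega\setminus\{x_*\},\end{gathered}$$
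*such that (1.1) with data $(\rho_0,0)$ has a unique strong solution on $[0,T']$ for every $T'<T$, and*
$$\|\rho(t)\|_\infty\asymp (T-t)^{-1/\gamma}\qquad\text{as }t\uparrow T .$$
*Moreover, $\rho(t)$ converges locally uniformly on $\overline\Omega\setminus\{x_*\}$ to a limit $\rho_T$. Near $x_*$,*
$$P(\rho_T)=|x-x_*|^{-\beta}f(x-x_*),$$
*where $f$ is positive, smooth away from $0$, and homogeneous of degree zero. Up to time $T$, $u$ stays bounded in $H^1$ and $\rho-\rho_*$ stays bounded in $L^s$ for $2\le s<d/\beta$.*

**Theorem 2.** *For every $\varepsilon\in(0,1)$ and $\bar\rho<\infty$ there is $\rho_0$ with*
$$\rho_0-\rho_*\in C_c^\infty(\Omega),\qquad 0<\rho_0\le\rho_*+\varepsilon,\qquad \|\rho_0-\rho_*\|_2\le\varepsilon,$$
*such that no strong solution of (1.1) on $[0,\varepsilon]$ with data $(\rho_0,0)$ satisfies $\rho\le\bar\rho$.*

In both theorems the initial energy is $O(\varepsilon^2)$. So the no-slip analogues of the theorems of [3, 4, 12] are false, and some extra hypothesis near the wall, as in [9, 17], is necessary. To my knowledge, Theorem 1 is also the first example of density blow-up for the unforced constant-viscosity system in two dimensions, or with $\gamma\ge1+2/\sqrt3$.

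In Theorem 1, $q$ is close to $d$, and $\rho_0$ vanishes at the single point $x_*$, where it is only Hölder continuous. Whether $C^\infty$ data of small energy can blow up remains open.

### The idea

Take $x_*=0$ with inner normal $e_d$, and write $x=(x',x_d)$. At a no-slip wall, angular variation of the pressure at one scale produces a uniform strain at all smaller scales. A pressure $|x|^{-\beta}f(x)$ with $\beta\ll1$ adds up such contributions from about $1/\beta$ scales. The result is a compression $u\approx-a\,x_de_d$ with $a\gg P$. It overwhelms the local damping by the pressure, on which the global existence proofs rest.

To leading order, the accumulated compression solves an ordinary differential equation whose nonlinearity is a convolution transform of $f$. We choose $f$ by deconvolution so that the compression is very strong. Traced backward in time, the flow then turns the singular density $\rho_T$ into a $W^{1,q}$ function. The exact solution comes from a fixed point argument in which $\rho$ is prescribed at time $T$ and $u$ at time $0$.

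Several ideas come from work on the Euler equations. Isolating a leading linear strain follows Kiselev and Šverák [13]. Using the radial exponent as a small parameter follows Elgindi [8]. Working backward from the singular time is in the spirit of [7]. That the wall adds a singular integral of the pressure to the effective viscous flux is known; see [17, 20].

### Notation

We keep the coordinates above. Inside $B_1$, both $\partial\Omega$ and the symmetric difference of $\Omega$ and $\{x_d>0\}$ lie in $\{|x_d|\le C|x|^2\}$. We write $(\nabla U)_{ij}=\partial_jU_i$ and use the operator norm on matrices. Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. Put
$$\Omega_r=\Omega\cap\{|x|>r\},\qquad [g]_r=\|g\|_{L^4(\Omega_r)}+\|g\|_{L^2(\Omega_1)},\qquad p=d-\tfrac12,\qquad\kappa=\tfrac1{100}.$$
Bounds for $[g]_r$ are always meant for all $0<r\le1$. Hölder's inequality on dyadic shells gives
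$$[g]_r\lesssim r^{d/4-1-\kappa}\quad\Longrightarrow\quad \||x|^{-\kappa}g\|_{L^p(\Omega\cap B_1)}+\||x|^{1/2}g\|_{L^2(\Omega\cap B_1)}\lesssim1.\tag{1.3}$$

We use the classical theory of the Dirichlet problem for $\mathcal L$ [1]. This includes the local $W^{2,s}$ and $C^2$ estimates up to the boundary. It also includes the fact that $\mathcal L-1:W^{2,s}\cap W_0^{1,s}\to L^s$ is an isomorphism for $1<s<\infty$, with inverses consistent with each other and with the variational one.

## 2. The Lamé system near a boundary point

The half-space Poisson kernel of $\mathcal L$ is the matrix (see [15])
$$N(y)=\frac{2y_d}{|S^{d-1}|(3\mu+\lambda)|y|^d}\Big(2\mu I+d(\mu+\lambda)\frac{y\otimes y}{|y|^2}\Big).$$
As $s\downarrow0$, $N(\cdot,s)$ is an approximate identity on $\mathbb R^{d-1}$. For a vector $e$, the field $Ne$ is a constant multiple of
$$(3\mu+\lambda)\,y_d|y|^{-d}e-(\mu+\lambda)\,y_d\nabla(e\cdot y\,|y|^{-d}).$$
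From this form one checks that $\mathcal LN=0$ on $\mathbb R^d\setminus\{0\}$, and that the vector of divergences of the columns is
$$\operatorname{div}N=\frac{4\mu}{|S^{d-1}|(3\mu+\lambda)}\nabla\frac{y_d}{|y|^d}.$$
Let $D=\operatorname{diag}(\mu,\dots,\mu,2\mu+\lambda)$ and $K=-D^{-1}\operatorname{div}N$. Then $K$ is homogeneous of degree $-d$. Its first $d-1$ components are odd in $y'$, and on the unit sphere $K_d(\omega)$ is a positive multiple of $d\omega_d^2-1$.

**Lemma 3.** *Let $m>0$ be locally Lipschitz on $(0,\infty)$, with $m=1$ on $[1,\infty)$ and $|rm'|\le\kappa m$. Suppose that*
$$|\Pi(x)|\lesssim m(|x|),\qquad[\nabla\Pi]_r\lesssim r^{d/4-1}m(r),$$
*and that $U\in H_0^1(\Omega)$ solves $\mathcal LU=\nabla\Pi+g$. Put*
$$B=1+\|g\|_{L^2\cap L^4}+\|U\|_{H^1},\qquad v(r)=\int_{\Omega\cap\{r<|y|<1\}}K\,\Pi\,dy .$$
*Then, with constants independent of $m$,*
$$[\nabla^2U]_r\lesssim r^{d/4-1}m(r)+B,\tag{2.1}$$
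$$|\nabla U(x)+v(|x|)\otimes e_d|+\frac{|U(x)+x_d\,v(|x|)|}{|x|}\lesssim m(|x|)+B\qquad(x\in\Omega).\tag{2.2}$$

*Proof.* Local estimates on balls of radius $1/2$ bound $U$ by $CB$ in $H^2$, $W^{2,4}$ and $C^1$ on $\Omega_1$. This handles $|x|>1$. Fix $r\le1$ and let $\chi_r(y)=\chi(4y/r)$. Write $U=V+W$, where $V,W\in H_0^1$ solve
$$(\mathcal L-1)V=\nabla(\chi_r\Pi),\qquad(\mathcal L-1)W=\nabla((1-\chi_r)\Pi)+g-U .$$

*The inner part.* The energy estimate gives $\|V\|_{H^1}\lesssim\|\chi_r\Pi\|_2\lesssim r^{d/2}m(r)$. Let $r\le s=|x|\le1$. Then $(\mathcal L-1)V=0$ on $\Omega\cap B(x,s/2)$. Since $0\in\partial\Omega$, Poincaré's inequality gives $\|V\|_{L^2(\Omega\cap B_{2s})}\lesssim s\|\nabla V\|_2$. The rescaled local estimate therefore yields
$$s^{-1}|V(x)|+|\nabla V(x)|+s|\nabla^2V(x)|\lesssim (r/s)^{d/2}m(r).\tag{2.3}$$

*The outer part.* The global estimate gives $\|W\|_{W^{2,4}}\lesssim r^{d/4-1}m(r)+B$. With (2.3), this proves (2.1). By Morrey's inequality,
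$$|\nabla W(x)-\nabla W(0)|+r^{-1}|W(x)-\nabla W(0)x|\lesssim m(r)+B\qquad(|x|=r).$$
The boundary condition gives $\nabla W(0)=\partial_dW(0)\otimes e_d$. It remains to show that
$$\partial_dW(0)=-v(r)+O(m(r)+B).\tag{2.4}$$

By (1.3), the right side of the equation for $W$ has norm $O(B)$ in $L^p+L^4$, uniformly in $r$. The trace theorem then gives $\|\nabla W\|_{L^p(\partial\Omega)}\lesssim B$.

Apply Green's formula to $N$ and $\chi W$ on $\Omega_s$, and let $s\downarrow0$. On $\partial\Omega$ we have $W=0$ and $|N|\lesssim|y|^{2-d}\in L^{p'}(\partial\Omega)$. So that part of the boundary contributes $O(B)$.

Since $W$ is $C^1$, $W(0)=0$, and $N$ is homogeneous of degree $1-d$, the integral over $\Omega\cap\partial B_s$ has the same limit as for the field $\Phi=\chi y_d\,\partial_dW(0)$ in the half-space. There $N$ vanishes on the flat boundary, so the limit is $\int_{y_d>0}N^T\mathcal L\Phi$. To evaluate this integral, replace $N$ by $N(\cdot+se_d)$, apply Green's formula again, and let $s\downarrow 0$. The approximate identity property gives the value $-D\partial_dW(0)$. Hence
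$$-D\partial_dW(0)=\int_\Omega N^T\mathcal L(\chi W)\,dy+O(B).$$

Now $\mathcal LW=\nabla((1-\chi_r)\Pi)+g-V$. The terms with derivatives of $\chi$ are $O(B)$. So is the term with $g-V$, because $N\in L^{4/3}(B_1)$. Integrate the remaining term by parts. Its boundary term is at most $C\int_{\partial\Omega\cap B_1}|y|^{2-d-\kappa}\lesssim1$. Thus
$$\partial_dW(0)=-\int_\Omega\chi(1-\chi_r)K\,\Pi\,dy+O(B),$$
which gives (2.4). ∎

## 3. The angular profile and the model equation

Fix $\ell=100+4/(\gamma-1)$.

**Lemma 4.** *There are $h_0>0$ and $f\in C^\infty(\mathbb R^d\setminus\{0\})$, homogeneous of degree zero with $0<f\le\rho_*^\gamma$, such that for all $A\in\mathbb R$,*
$$e^{-\gamma A}\int_{S^{d-1}\cap\{\omega_d>0\}}K(\omega)f(\omega',e^{-A}\omega_d)\,d\omega=h(A)\,e_d,\qquad h(A):=h_0e^{-(A-\ell)^2}.\tag{3.1}$$

*Proof.* We seek $f(y)=F(\log(|y_d|/|y'|))$ with $F$ bounded. The first $d-1$ components of the integral then vanish by symmetry. Write $\omega_d=\sin\phi$ and $s=\log\tan\phi$. We have
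$$(d\sin^2\phi-1)\cos^{d-2}\phi=-(\sin\phi\cos^{d-1}\phi)'.$$
After an integration by parts, the last component of the integral is therefore a fixed positive multiple of
$$\int_{\mathbb R}k(s)F'(s-A)\,ds,\qquad k(s)=e^s(1+e^{2s})^{-d/2}.$$
The beta integral gives
$$\hat k(\xi)=\frac{\Gamma(\frac{1-i\xi}2)\,\Gamma(\frac{d-1+i\xi}2)}{2\,\Gamma(d/2)} .$$
So $1/\hat k$ is entire, and by Stirling's formula it grows at most exponentially on horizontal strips.

Let $H(A)=e^{\gamma A-(A-\ell)^2}$. Then $\hat H/\hat k$ is entire and has Gaussian decay on horizontal strips. Its inverse Fourier transform $j$ is real and satisfies $k*j=H$. By shifting contours, $j$ and all its derivatives decay faster than every exponential.

Take $F'(s)=j(-s)$. The decay shows that $f$ extends smoothly across $y_d=0$ and $y'=0$. Add a constant to make $f$ positive, and then multiply by a small positive constant. ∎

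**Lemma 5.** *The problem $(zA')'=h(A)$, $A(0)=0$, has a solution $A\in C^2([0,\infty))$ with $A''$ bounded and*
$$A'>0,\qquad\frac{\ell}{1+z}-\frac C{(1+z)^2}\le A'(z)\le\frac C{1+z}.\tag{3.2}$$
*The function $h\circ A$ and its derivative decay faster than every power of $z$. There is $z_0>0$ such that $A'\ge h(0)$ on $[0,z_0]$ and $zA'\ge\ell$ on $[z_0,\infty)$.*

*Proof.* Since $h$ is bounded and Lipschitz, Picard iteration solves
$$A(z)=\int_0^z\log(z/s)\,h(A(s))\,ds$$
on $[0,\infty)$. Then $A'(z)=\int_0^1h(A(sz))\,ds>0$, and $A'$ and $A''$ are bounded. As $zA'$ increases, $A\to\infty$. Define $z_0$ by $A(z_0)=\ell$.

On $[0,z_0]$ the function $h\circ A$ increases, hence so does $A'$. Therefore $A'\ge h(0)$ there, and $z_0A'(z_0)\ge A(z_0)=\ell$. It follows that $zA'\ge\ell$ and $A\ge\ell+\ell\log(z/z_0)$ for $z\ge z_0$. This gives the decay of $h\circ A$ and of its derivative. Finally $zA'\le\int_0^\infty h(A)\,dz<\infty$, and (3.2) follows. ∎

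## 4. The fixed-point set

Let $T$ be small and $\beta=T^2$. We use the backward time $\tau=T-t\in[0,T]$. For $r>0$ define
$$n(r)=\min(r,1)^{-\beta},\qquad c(r)=\frac{n(r)-1}\beta,\qquad z=\tau c(r),\qquad\zeta=1+z,$$
$$m(\tau,r)=n\,\zeta^{-4},\qquad a(\tau,r)=c\,A'(z).$$
We also regard these as functions of $x$ through $r=|x|$. The function $m$ will bound the pressure, and $a$ is the model rate of compression.

For $r<1$ we have $-rc'=n$ and $c\lesssim r^{-\kappa}$. For all $r$ we have $\tau n=\tau+\beta z\le T\zeta$. Hence
$$|r\partial_r\log\zeta|\le T,\qquad|r\partial_r\log m|\le5T,\qquad\int_0^Tn\zeta^{-2}\,d\tau=T\,\frac{1+\beta c}{1+Tc}\le T.\tag{4.1}$$

On $B_1$ define the model pressure
$$\bar P(\tau,x)=|x|^{-\beta}e^{-\gamma A(z)}f(x',e^{-A(z)}x_d).$$
By (3.2), $\bar P\lesssim m$. At fixed $\tau$ we have $\partial a/\partial c=h(A(z))$. So (3.1) gives the identity on which the construction rests:
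$$\int_{\{r<|y|<1,\ y_d>0\}}K\bar P\,dy=e_d\int_0^{c(r)}h(A(\tau s))\,ds=a(\tau,r)\,e_d.\tag{4.2}$$

The terminal density is $\rho_T=P_T^{1/\gamma}$, where
$$P_T(x)=\chi(x/R)\,|x|^{-\beta}f(x)+(1-\chi(x/R))\,\rho_*^\gamma .$$
Fix $R\in(0,1)$ so small that $\|\rho_T-\rho_*\|_2\le\varepsilon/2$ for all $\beta\le1/2$. Then
$$n\lesssim P_T\le\rho_*^\gamma n,\qquad|\nabla\log\rho_T|\lesssim|x|^{-1}\mathbf 1_{B_1}.$$

**Order of the constants.** From now on, $C$ and the constants in $\lesssim$ depend only on $\Omega,x_*,\mu,\lambda,\gamma,\rho_*$ and $R$. We shall choose large numbers $M$, $Z$, $\Lambda$, in this order. Constants $C_M$ and $C_Z$ may also depend on $M$ and $Z$ respectively, but not on $\Lambda$ or $T$. Every statement is made for $T$ small enough in terms of all of these and $\varepsilon$.

Define the tolerance
$$\theta(z)=\min\{1,e^{\Lambda(z-Z)}\},\qquad\Theta(\tau,r)=\frac{c\,\theta(z)}\zeta .$$
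Since $m\le1+\beta c/\zeta$ and $\theta\ge e^{-\Lambda Z}$, for any fixed $C$ and small $T$ we have
$$Cm\le C+\tfrac12\Theta.\tag{4.3}$$

Let $\mathcal K$ be the set of $u\in H^1(0,T;H_0^1(\Omega))$ with the following two properties. First,
$$u(0)=0,\qquad\|u_t\|_{L^2(0,T;H^1)}\le MT^{-1/2}.\tag{4.4}$$
Second, there is a function $b\ge1$ with $\|b\|_{L^2(0,T)}\le T^{-9/20}$ such that $w(\tau)=-u(T-\tau)$ satisfies, for a.e. $\tau$,
$$[\nabla^2w(\tau)]_r\le Mr^{d/4-1}m(\tau,r)+b(\tau),\tag{4.5}$$
$$|\nabla w-a\,e_d\otimes e_d|+\frac{|w-a\,x_de_d|}{|x|}\le\Theta+b(\tau)\quad\text{on }\Omega.\tag{4.6}$$
In particular $\|u(t)\|_{H^1}\le M$ and $\int_0^Tb\le T^{1/20}$.

**Lemma 6.** *If $M$ is large, $\mathcal K$ is nonempty, convex and weakly compact.*

*Proof.* Convexity and boundedness are clear. Let $u_k\in\mathcal K$ converge strongly, with associated functions $b_k$. After passing to convex combinations, we may assume that $b_k$ converges in $L^2$ and almost everywhere. Then (4.5) and (4.6) pass to the limit. So $\mathcal K$ is closed, and hence weakly compact.

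To construct an element, take a smooth function $\delta$ that vanishes on $\partial\Omega$ and has $\nabla\delta(0)=e_d$. Put $w^0=\chi\,\delta\,a\,e_d$. For $r<1$ we have $r\partial_ra=-n\,h(A(z))$. By Lemma 5, on $B_1$,
$$|x||\nabla a|+|x|^2|\nabla^2a|\lesssim m,\qquad a+|a_\tau|+|x||\nabla a_\tau|\lesssim|x|^{-2\kappa}.$$
Thus $|\nabla^2w^0|\lesssim m/|x|+|x|^{-2\kappa}$, and the left side of (4.6) for $w^0$ is $O(m+1)$.

Set $u(t)=-\psi\,w^0(T-t)$ with $\psi=t/(t+T|x|^{3/2})$. This cutoff satisfies
$$1-\psi+|x||\nabla\psi|+|x|^2|\nabla^2\psi|\lesssim(T/t)^{2/5}|x|^{3/5},$$
$$\int_0^T(|\psi_t|+|x||\nabla\psi_t|)^2dt\lesssim T^{-1}|x|^{-3/2}.$$
Since $|x|^{-3/2-4\kappa}\in L^1(B_1)$, (4.4) holds for large $M$. Since $|x|^{-2/5-2\kappa}\in L^4(B_1)$, and by (4.3), the bounds (4.5) and (4.6) hold with $b=C(T/t)^{2/5}$. This $b$ has $L^2$ norm $O(T^{1/2})$. ∎

## 5. The density

Fix $u\in\mathcal K$. Let $X(\tau,y)$ be the flow of $w$ with $X(0,y)=y$. Define $J$ and $\rho$ by
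$$J(\tau,y)=\exp\int_0^\tau\operatorname{div}w(s,X(s,y))\,ds,\qquad \rho(T-\tau,X(\tau,y))=\frac{\rho_T(y)}{J(\tau,y)},\tag{5.1}$$
and put $P=\rho^\gamma$.

**Lemma 7.** *Formula (5.1) defines a solution of $\rho_t+\operatorname{div}(\rho u)=0$ with $\rho(T)=\rho_T$. It is continuous and positive on $[0,T]\times(\overline\Omega\setminus\{0\})$, and $\rho\gtrsim1$ on $\Omega_1$. For $\sigma\in\{\rho,P\}$,*
$$\sigma(T-\tau,x)\lesssim m(\tau,|x|),\qquad[\nabla\sigma(T-\tau)]_r\lesssim r^{d/4-1}m(\tau,r).\tag{5.2}$$
*Moreover, $\rho_0:=\rho(0)$ satisfies*
$$\int_\Omega\frac{|\nabla P(\rho_0)|^2}{\rho_0}\,dx\lesssim\frac1T.\tag{5.3}$$

*Proof.* **Step 1: trajectories.** Away from $0$, $w$ is locally in $L^2_\tau C^{1,1-d/4}_x$, and it vanishes on $\partial\Omega$. So trajectories are locally well defined. Along a trajectory put
$$I(\tau)=\int_0^\tau\frac c\zeta(s,|X(s)|)\,ds .$$
Then $\int_0^\tau(\Theta+b)\le I+1$. By (3.2) and (4.6), $|\frac d{d\tau}\log|X||\lesssim I'+b$. So by (4.1),
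$$\frac d{d\tau}\log\zeta(\tau,|X|)=I'+O(T)(I'+b).$$
Integrating, and using (4.1) again to pass from $|X|$ to $|y|$, we get
$$\Big|\log\frac{|X|}{|y|}\Big|\lesssim I+1,\qquad e^{I/2-1}\le\zeta(\tau,|X|),\ \zeta(\tau,|y|)\le e^{2I+1}.\tag{5.4}$$

In particular $I$ is bounded in terms of $\zeta(T,|y|)$, so a trajectory starting at $y\ne0$ reaches neither $0$ nor infinity. For a trajectory traced back from $(\tau,x)$ with $x\neq0$, the same differential identity bounds the increment of $I$ by $2\log\zeta(\tau,|x|)+2$, with the same conclusion. Hence $X(\tau,\cdot)$ is a $C^1$ diffeomorphism of $\Omega$ with Jacobian $J$, and a homeomorphism of $\overline\Omega\setminus\{0\}$. So $\rho$ is well defined, continuous and positive, and it solves the continuity equation.

Let $\alpha=\int_0^\tau a(s,|X(s)|)\,ds$. By (3.2) and (5.4),
$$CI\ge\alpha\ge\ell I-C\int_0^\tau I'e^{-I/2}\,ds\ge\ell I-C .$$
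By (4.6) and $a\ge0$,
$$|\log J-\alpha|\le3(I+1),\qquad -(I+1)\le\log(|X|/|y|)\le\alpha+I+1.$$
Therefore
$$e^{(\ell-3)I}\lesssim J\lesssim e^{CI},\qquad e^{-I}\lesssim\frac{|X|}{|y|}\lesssim Je^{4I}.\tag{5.5}$$

It follows that $\sigma\circ X\lesssim n(|y|)/J$ and $n(|y|)\lesssim n(|X|)(Je^{4I})^\beta$. Since $\zeta^4\lesssim e^{8I}$ at both points and $\ell\ge100$,
$$\sigma\circ X\lesssim\min\{m(\tau,|X|),\,m(\tau,|y|)\}.\tag{5.6}$$
If $|X|>1$, then $I\le2$ by (5.4). In that case $J\asymp1$, $|y|\gtrsim1$ and $\rho\circ X\asymp1$.

**Step 2: the logarithmic gradient.** Since $a\ge0$, (4.6) gives $\xi\cdot(\nabla w)\xi\ge-(\Theta+b)|\xi|^2$ for all vectors $\xi$. Hence $|\nabla X(s)\nabla X(\tau)^{-1}|\lesssim e^{I(\tau)}$ for $s\le\tau$. Differentiating the logarithm of (5.1) in $y$ yields
$$|\nabla\log\rho|\circ X\lesssim e^IQ(y),\qquad Q(y):=|\nabla\log\rho_T(y)|+\int_0^T|\nabla^2w|(s,X(s,y))\,ds.\tag{5.7}$$

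By (5.4) and (5.5), $X(s,\cdot)$ maps $\Omega_r$ into $\Omega_{r'}$, where $r'=C^{-1}r\,\zeta(s,r)^{-2}\le r$. As $J\gtrsim1$, it follows that $[g\circ X(s)]_r\lesssim[g]_{r'}$ for every $g$. Also, since $\zeta(s,r')\ge\zeta(s,r)$,
$$(r')^{d/4-1}m(s,r')\le (r')^{d/4-1-\beta}\zeta(s,r)^{-4}\lesssim r^{d/4-1}n(r)\,\zeta(s,r)^{-2}.$$
So (4.5) and (4.1) give, once $MT\le1$,
$$[Q]_r\lesssim(1+MT)\,r^{d/4-1}+\int_0^Tb\lesssim r^{d/4-1}.\tag{5.8}$$

**Step 3: the gradient bounds.** By (5.7) and a change of variables,
$$\int_{\Omega_r}|\nabla\sigma|^4dx\lesssim\int_{\{|X|>r\}}n(|y|)^4J^{-3}e^{4I}Q^4\,dy .$$
Where $|X|>r$, (5.5) gives $J^{-1}\lesssim e^{4I}\min(1,|y|/r)$. We apply this to the factor $J^{-5/2}$. What remains is
$$J^{-1/2}e^{14I}\lesssim e^{-32I}\lesssim\zeta(\tau,|y|)^{-16}.$$
Using (5.8) on dyadic shells, and then (4.1),
$$\int_{\Omega_r}|\nabla\sigma|^4dx\lesssim1+\sum_{s=2^{-j}\le1}m(\tau,s)^4\min(1,s/r)^{5/2}s^{d-4}\lesssim r^{d-4}m(\tau,r)^4 .$$
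The sum is geometric on both sides of $s=r$, because $d-4\le-1$ and $d-4+\frac52\ge\frac12$. The bound $\|\nabla\sigma\|_{L^2(\Omega_1)}\lesssim1$ follows from (5.7), (5.8) and the end of Step 1. This proves (5.2).

Finally take $\tau=T$. Since $(\gamma-1)(\ell-3)\ge4$ and $n\le\zeta(T,\cdot)$, the integral in (5.3) is at most
$$C\int\rho_T^{2\gamma-1}J^{2-2\gamma}e^{2I}Q^2\,dy\lesssim\int n^2e^{-6I}Q^2\,dy\lesssim\int n\,\zeta(T,|y|)^{-2}Q^2\,dy .$$
By (5.8), $\int Q^2\lesssim1$ on $\Omega_1$ and on each dyadic shell in $B_1$. So the last integral is at most
$$C+C\int_0^1\frac{n(r)}{(1+Tc(r))^2}\frac{dr}r=C+\frac CT.\qquad∎$$

We next show that the true pressure generates the model strain, with an error smaller than the tolerance.

**Lemma 8.** *For $Z$ large and then $\Lambda$ large, the vector*
$$v(\tau,r)=\int_{\Omega\cap\{r<|x|<1\}}K(x)P(T-\tau,x)\,dx$$
*satisfies $|v-a\,e_d|\le\frac14\Theta+C_Z$.*

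*Proof.* Let $x=X(\tau,y)$, $c=c(|x|)$ and $z=\tau c$, and suppose $z\le Z$. By (5.4), $I\le C_Z$ and $C_Z^{-1}\le|X(s)|/|x|\le C_Z$ for $0\le s\le\tau$. Hence
$$\tau\,|c(|X(s)|)-c|\le C_Z\,\tau n(|x|)\le C_ZT.$$
As functions of $c$ at fixed time, $a$ and $\Theta$ have Lipschitz constants at most $h_0$ and $1+\Lambda$. Therefore
$$\begin{aligned}&\int_0^\tau\Big(|a(s,|X(s)|)-cA'(sc)|+\Theta(s,|X(s)|)+b(s)\Big)ds\\&\qquad\le\int_0^z\theta+C_Z\Lambda T+T^{1/20}\le\frac{2\theta(z)}\Lambda=:\eta .\end{aligned}$$
The last step uses $\int_0^z\theta\le\theta(z)/\Lambda$, the bound $\theta\ge e^{-\Lambda Z}$, and the smallness of $T$.

By (4.6), the trajectory solves $\dot X=cA'(sc)X_de_d$ up to an error of size $C_Z\eta|x|$ in $L^1(0,\tau)$. Integrating this linear equation, and integrating $\operatorname{div}w$, gives
$$|y-(x',e^{-A(z)}x_d)|\le C_Z\eta|x|,\qquad|\log J-A(z)|\le3\eta .$$
There is $R_Z\in(0,1)$, independent of $\Lambda$ and $T$, such that $|x|\le R_Z$ forces $|y|\le R/2$. In that case $P=|y|^{-\beta}f(y)J^{-\gamma}$. Now $f$ is Lipschitz on the sphere, $|(|y|/|x|)^{-\beta}-1|\le C_Z\beta$, and $\beta\le\eta$. We conclude that
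$$|P(T-\tau,x)-\bar P(\tau,x)|\le\frac{C_Z}\Lambda\,n\,\theta(z)\qquad\text{if } z\le Z\text{ and }|x|\le R_Z.\tag{5.9}$$
Elsewhere in $\Omega\cap B_1$ we use $P+\bar P\le Cm$, where $C$ does not depend on $Z$.

Now compare $v$ with (4.2). Replacing the half-space by $\Omega$ costs at most
$$C\int_{B_1\cap\{|x_d|\le C|x|^2\}}|x|^{-d-\beta}dx\lesssim1.$$
The region $|x|>R_Z$ costs $C_Z$. On the rest we use the substitution $n\,dr/r=-dc$. With $z=\tau c(r)$, this gives
$$|v-ae_d|\le C_Z+\frac{C_Z}{\Lambda\tau}\int_0^{\min(z,Z)}\theta(s)\,ds+\mathbf 1_{z>Z}\,\frac C\tau\int_Z^\infty\frac{ds}{(1+s)^4}.$$
If $z\le Z$, then $\tau^{-1}\int_0^z\theta\le c\,\theta(z)\le(1+Z)\Theta$. If $z>Z\ge1$, then $\tau^{-1}\le2c/\zeta=2\Theta$. In both cases
$$|v-ae_d|\le C_Z+(C_Z\Lambda^{-1}+CZ^{-3})\,\Theta .$$
Choose $Z$, and then $\Lambda$, so that the coefficient of $\Theta$ is at most $1/4$. ∎

We also require $Z\ge z_0+1$ and $3e^{-\Lambda}\le h(0)$. The last assertion of Lemma 5 then gives $a\ge3\Theta$. By (4.6), $\operatorname{div}w\ge-3b$, so
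$$J\ge\exp(-3T^{1/20}).\tag{5.10}$$

## 6. The velocity

With $u$ and $\rho$ as above, we solve forward in time the linear problem
$$\rho U_t-\mathcal LU=-\nabla P-\rho\,u\cdot\nabla u,\qquad U(0)=0.\tag{6.1}$$

**Lemma 9.** *Problem (6.1) has a unique solution $U\in H^1(0,T;H_0^1)$. With $g=\rho(U_t+u\cdot\nabla u)$,*
$$\|\sqrt\rho\,U_t\|_{L^\infty L^2}+\|U_t\|_{L^2H^1}\lesssim T^{-1/2},\qquad\|g\|_{L^2(0,T;L^2\cap L^4)}\lesssim T^{-2/5}.\tag{6.2}$$

*Proof.* Here $b$ stands for $b(T-t)$.

**Step 1: the coefficients.** By (4.6) and (5.2), on $\Omega\cap B_1$ we have
$$\rho+P\lesssim|x|^{-\kappa},\qquad|\nabla u|+|u|/|x|\lesssim b\,|x|^{-\kappa}.$$
On $\Omega_1$ we have $\rho\asymp1$ and $|\nabla u|\le b$. Also (1.3) applies to $\nabla\rho$ and $\nabla P$. The equations
$$\rho_t=-u\cdot\nabla\rho-\rho\operatorname{div}u,\qquad P_t=-u\cdot\nabla P-\gamma P\operatorname{div}u$$
then give
$$\|\rho_t\|_2+\|P_t\|_2\lesssim b+M.\tag{6.3}$$

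For $V\in H_0^1$ we claim that
$$\int|\rho_t||u||\nabla u||V|\lesssim M^2b\,\|V\|_{H^1},\tag{6.4}$$
$$\|V\|_{H^1}\lesssim\|\sqrt\rho\,V\|_2+\|\nabla V\|_2,\qquad\|\rho V\|_{L^2\cap L^4}\lesssim\|\sqrt\rho\,V\|_2^{1/5}\|V\|_{H^1}^{4/5}.\tag{6.5}$$

On $B_1$, the integrand in (6.4) is at most
$$Cb\,\big(|x|^{-\kappa}|\nabla\rho||u|^2|V|+|x|^{-2\kappa}|u||\nabla u||V|\big).$$
For the first term use (1.3) and $H^1\subset L^{3p'}$, where $3p'=9$ if $d=2$ and $3p'=5$ if $d=3$. For the second use Hölder's inequality with exponents $6,6,2,6$. On $\Omega_1$ use $|\nabla u|\le b$ once, and put $\nabla\rho$, $u$ and $V$ in $L^4$.

The first bound in (6.5) follows from Poincaré's inequality on $\Omega\cap B_1$ and from $\rho\gtrsim1$ on $\Omega_1$. For the second, Hölder's inequality gives
$$\|\rho V\|_4\le\|\sqrt\rho\,V\|_2^{1/5}\|\rho^{9/8}V\|_{16/3}^{4/5}.$$
The last norm is $O(\|V\|_{H^1})$, because $\rho^{9/8}$ is bounded in $L^{48}+L^\infty$. The $L^2$ bound follows from this on $B_1$, and is immediate on $\Omega_1$.

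**Step 2: the energy estimate.** Use Galerkin approximations with basis functions in $C_c^\infty(\Omega)$. The mass matrix is positive definite. By (4.4), (6.3) and (6.4), this matrix and the right side are $H^1$ in time. So we may differentiate the Galerkin system in $t$ and test it with $V=U_t$. Using $\frac12\int\rho_t|V|^2=\int\rho\,(u\cdot\nabla V)\cdot V$ and $\mu+\lambda\ge0$, we get
$$\begin{aligned}\frac12\frac d{dt}\|\sqrt\rho\,V\|_2^2+\mu\|\nabla V\|_2^2&\le\int\Big(P_t\operatorname{div}V-\rho\,(u\cdot\nabla V)\cdot V-(\rho\,u\cdot\nabla u)_t\cdot V\Big)\\&\lesssim M^2b\,\|V\|_{H^1}+M\big(\|V\|_{H^1}+\|u_t\|_{H^1}\big)\|\rho V\|_4 .\end{aligned}$$
By (6.5) and Young's inequality,
$$\frac d{dt}\|\sqrt\rho\,V\|_2^2+C^{-1}\|V\|_{H^1}^2\le M^{-2}\|u_t\|_{H^1}^2+C_M\big(b^2+\|\sqrt\rho\,V\|_2^2\big).$$

At $t=0$ we have $U=u=0$. The equation then gives $\int\rho_0|V|^2=-\int\nabla P(\rho_0)\cdot V$, so $\|\sqrt{\rho_0}\,V(0)\|_2^2\lesssim1/T$ by (5.3). Gronwall's inequality yields
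$$\sup_t\|\sqrt\rho\,V\|_2^2+\int_0^T\|V\|_{H^1}^2\,dt\lesssim e^{C_MT}\big(T^{-1}+C_MT^{-9/10}\big)\lesssim T^{-1}.$$
A weak limit solves (6.1) and satisfies the first bound in (6.2). For uniqueness, test the equation for a difference of two solutions with the time derivative of that difference.

**Step 3: the inertial term.** By (6.5) and Hölder's inequality in time, $\rho U_t$ has norm at most $CT^{1/10}T^{-1/2}=CT^{-2/5}$ in $L^2(0,T;L^2\cap L^4)$.

On $B_1$ we have $\rho|\nabla u|\lesssim b^{11/12}|x|^{-2\kappa}|\nabla u|^{1/12}$, and the last two factors lie in $L^{24}$. On $\Omega_1$ we interpolate $\nabla u$ between $L^2$ and $L^\infty$. Thus
$$\|\rho\,u\cdot\nabla u\|_{L^2\cap L^4}\lesssim\|u\|_6\|\rho\nabla u\|_{L^3\cap L^{12}}\lesssim M^2b^{11/12}.$$
The $L^2(0,T)$ norm of $M^2b^{11/12}$ is at most $M^2T^{1/24-33/80}$. This is at most $T^{-2/5}$ for small $T$. ∎

## 7. Proof of Theorem 1

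**The map $u\mapsto U$ sends $\mathcal K$ into itself.** For large $M$, (6.2) gives (4.4). For a.e. $t$ we have $\mathcal LU=\nabla P+g$. By (4.1) and (5.2), Lemma 3 applies with the weight $m(\tau,\cdot)$. By (6.2), its quantity $B$ satisfies $\|B\|_{L^2(0,T)}\lesssim T^{-2/5}$.

Let $W(\tau)=-U(T-\tau)$. By (2.2), Lemma 8 and (4.3),
$$|\nabla W-a\,e_d\otimes e_d|+\frac{|W-a\,x_de_d|}{|x|}\le2|v-ae_d|+Cm+CB\le\Theta+C_ZB .$$
Together with (2.1), this gives (4.5) and (4.6) for $W$, for large $M$ and with $b=C_ZB$. This $b$ is admissible, because $C_ZT^{-2/5}\le T^{-9/20}$ for small $T$.

**The map is weakly continuous.** The weak topology on $\mathcal K$ is metrizable, so it suffices to consider a sequence $u_k\rightharpoonup u$ in $\mathcal K$. By Rellich's theorem, $u_k\to u$ in $C([0,T];L^2_{\rm loc}(\overline\Omega))$. Interpolating with (4.5) gives convergence in $L^2(0,T;C^1(E))$ for every compact $E\subset\overline\Omega\setminus\{0\}$.

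By (5.4), the trajectories traced back from a given point stay in one such compact set for all $k$. Hence they converge, and $\rho_k\to\rho$ pointwise, with $\rho_k+P_k\lesssim n$. We can therefore pass to the limit in (6.1) in the sense of distributions. By uniqueness, $U_k\rightharpoonup U$.

The Schauder–Tychonoff theorem now gives $u\in\mathcal K$ with $U=u$. The pair $(\rho,u)$ solves (1.1) on $(0,T)$, with $u(0)=0$ and $\rho(T)=\rho_T$.

**The size of the data.** The compatibility condition is (5.3). By (6.3),
$$\sup_t\|\rho(t)-\rho_T\|_2\lesssim T^{1/20}+MT,$$
so $\|\rho(t)-\rho_*\|_2\le\varepsilon$ for all $t$.

For the upper bound, write $x=X(T,y)$. If $\beta c(|y|)\le T^{1/2}$, then (5.10) gives
$$\rho_0(x)\le\rho_*(1+T^{1/2})\exp(3T^{1/20})\le\rho_*+\varepsilon .$$
Otherwise $\zeta(T,|y|)\ge T^{-1/2}$. Then (5.6) gives $\rho_0(x)\lesssim\zeta(T,|y|)^{-3}\le T^{3/2}$.

**Regularity before time $T$.** Fix $T'<T$. In this paragraph constants may depend on all parameters and on $T'$.

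For $\tau\ge T-T'$ we have $\zeta\gtrsim n$, so $m\lesssim r^{3\beta}$ for $r\le1$. Let $q=d/(1-2\beta)$. By (5.2), the $L^q$ norms of $\nabla\rho$ and $\nabla P$ on the shell $|x|\asymp r$ are $O(r^{d/q-1+3\beta})=O(r^\beta)$. These bounds are summable over dyadic $r$. So $\rho-\rho_*$ and $P-\rho_*^\gamma$ are bounded in $H^1\cap W^{1,q}$ on $[0,T']$.

From $\mathcal Lu=\nabla P+g$ and (6.2) we get $u\in L^2(0,T';H^2\cap W^{2,q})$. For such a velocity, the linear theory of the continuity equation (see [6]) gives $\rho-\rho_*\in C([0,T'];H^1\cap W^{1,q})$. Next,
$$\|u\|_{H^2}\lesssim1+\|u\|_6\|\nabla u\|_3\lesssim1+\|u\|_{H^2}^{1/2},$$
so $u\in L^\infty(0,T';H^2)$. Consequently $g=\rho(u_t+u\cdot\nabla u)\in L^2(0,T';H_0^1)$. Also $g_t=\mathcal Lu_t-\nabla P_t\in L^2(0,T';H^{-1})$. Hence $g\in C([0,T'];L^2)$, and so $u\in C([0,T'];H^2)$.

This proves (1.2). Uniqueness follows from Lemma 10 below.

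**Blow-up.** By (5.2),
$$\|P(T-\tau)\|_\infty\lesssim\sup_{c\ge0}\frac{1+\beta c}{(1+\tau c)^4}\le1+\frac\beta\tau .$$
Conversely, choose $y\in\Omega$ with $\tau c(|y|)=1$. By (5.4) and (5.5), $J(\tau,y)\lesssim1$. Therefore
$$P(T-\tau,X(\tau,y))\gtrsim n(|y|)=1+\frac\beta\tau .$$
This is the asserted rate. The convergence to $\rho_T$ is the continuity statement of Lemma 7. The remaining bounds follow from (4.4), from $\rho\lesssim n$, and from the $L^2$ bound above. ∎

## 8. Smooth data

The following estimate is of the type proved by Germain [10]. We include the short proof.

**Lemma 10.** *Let $(\rho,u)$ and $(\tilde\rho,\tilde u)$ be strong solutions on $[0,T']$ that start from rest. Suppose $\tilde\rho\le\bar\rho$ and $\|\tilde\rho_0-\rho_*\|_2\le1$. Then*
$$\sup_{t\le T'}\|\tilde\rho(t)-\rho(t)\|_2\le C\|\tilde\rho_0-\rho_0\|_2 ,$$
*where $C$ depends on $(\rho,u)$, $T'$ and $\bar\rho$, but not otherwise on $(\tilde\rho,\tilde u)$.*

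*Proof.* The potential energy density $(s^\gamma-\rho_*^\gamma-\gamma\rho_*^{\gamma-1}(s-\rho_*))/(\gamma-1)$ is comparable to $(s-\rho_*)^2$ on $[0,\bar\rho]$. So the energy identity gives $\|\tilde\rho-\rho_*\|_2\le C$. For $V\in H_0^1$ we have
$$\rho_*\|V\|_2^2\le\|\sqrt{\tilde\rho}\,V\|_2^2+\|\tilde\rho-\rho_*\|_2\|V\|_4^2.$$
With the Gagliardo–Nirenberg inequality, this gives $\|V\|_{H^1}\lesssim\|\sqrt{\tilde\rho}\,V\|_2+\|\nabla V\|_2$.

Put $\eta=\tilde\rho-\rho$, $V=\tilde u-u$ and $\dot u=u_t+u\cdot\nabla u$. Then
$$\eta_t+\operatorname{div}(\eta\tilde u)+\operatorname{div}(\rho V)=0,$$
$$\tilde\rho(V_t+\tilde u\cdot\nabla V)-\mathcal LV+\nabla(\tilde P-P)=-\eta\dot u-\tilde\rho\,V\cdot\nabla u .$$
Test the first equation with $\eta$, and write $\operatorname{div}\tilde u=\operatorname{div}u+\operatorname{div}V$. Since $\eta$ is bounded and $\nabla\rho\in L^\infty L^q$ with $q>d$,
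$$\frac d{dt}\|\eta\|_2^2\lesssim\|\nabla u\|_\infty\|\eta\|_2^2+\|\eta\|_2\|V\|_{H^1}.$$
Test the second equation with $V$, and use $|\tilde P-P|\lesssim|\eta|$:
$$\frac d{dt}\|\sqrt{\tilde\rho}\,V\|_2^2+2\mu\|\nabla V\|_2^2\lesssim(1+\|\dot u\|_4)\|\eta\|_2\|V\|_{H^1}+\|\nabla u\|_\infty\|\sqrt{\tilde\rho}\,V\|_2^2 .$$
Add the two inequalities and absorb $\|\nabla V\|_2$. The claim follows from Gronwall's inequality, because $\|\nabla u\|_\infty+\|\dot u\|_4^2\in L^1(0,T')$. ∎

*Proof of Theorem 2.* Let $(\rho,u)$ be the solution given by Theorem 1 with $\varepsilon/2$ in place of $\varepsilon$. Choose $T'<T$ with $\|(\rho(T')-\bar\rho)_+\|_2>0$.

Cut off $\rho_0-\rho_*$ near $\partial\Omega$ and near infinity, mollify it, and multiply it by $1-1/k$. This gives densities $\rho_0^k$ with
$$\rho_0^k-\rho_*\in C_c^\infty(\Omega),\qquad\rho_*/k\le\rho_0^k\le\rho_*+\varepsilon,\qquad\|\rho_0^k-\rho_0\|_2\to0 .$$
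Suppose that for infinitely many $k$ there were a strong solution on $[0,\varepsilon]$ with data $(\rho_0^k,0)$ and density at most $\bar\rho$. Lemma 10 would then give $\rho(T')\le\bar\rho$, contrary to the choice of $T'$. So $\rho_0^k$ has the required properties for all large $k$. ∎
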